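\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ob}{ob}

\begin{document}

\title[Hodge numbers of Fourier--Mukai partners]{Hodge numbers of Fourier--Mukai partners\\ of large Kodaira dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that derived equivalent smooth complex projective varieties of dimension $n$ have the same Hodge numbers if their Kodaira dimension, or their anticanonical Iitaka dimension, is at least $n-2$. The same holds if the general fibre of the Iitaka fibration is birational to an abelian variety. The proof rests on the derived invariance of $p$-adic volumes, which we establish for torsors under abelian varieties and for tame K3 surfaces. For K3 surfaces, the volume is recovered from a sparse set of coefficients of the generating series for the volumes of Hilbert schemes of points.
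\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two smooth projective varieties $X$ and $Y$ are \emph{Fourier--Mukai partners} if there is an equivalence
$$\Phi:D(X)\to D(Y)$$
of their bounded derived categories of coherent sheaves. Over $\C$, the invariance of Hochschild homology shows that the sums $\sum_{i-j=k}h^{i,j}$ agree for $X$ and $Y$. A conjecture going back to Kontsevich, and implied by Orlov's conjecture on motives \cite{Or2}, predicts that
\begin{equation}\label{hodge}
h^{i,j}(X)=h^{i,j}(Y)\qquad\text{for all } i,j.
\end{equation}

Popa and Schnell \cite{PS} proved the invariance of $h^{0,1}$, and with it the conjecture for threefolds. The numbers $h^{0,j}$ were treated by Abuaf \cite{Ab} in dimension four, and by Caucci--Pareschi \cite{CP} for varieties of maximal Albanese dimension. If $\omega_X$ or $\omega_X^{-1}$ is big, Kawamata \cite{Ka} showed that $X$ and $Y$ are $K$-equivalent, so (\ref{hodge}) follows by motivic or $p$-adic integration \cite{Ba,It}. For smaller Kodaira dimension, partners need not be birational; their canonical fibrations were compared by Toda \cite{To} and Lieblich--Olsson \cite{LO}. The conjecture fails in positive characteristic, by an example of Addington--Bragg \cite{AB} fibred in abelian surfaces. For singular varieties, see \cite{Kon}.

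\bigskip

In this paper we prove (\ref{hodge}) in all dimensions $n$ when the Kodaira dimension is at least $n-2$. The general conjecture remains open. In particular, our method does not apply to an arbitrary equivalence between Calabi--Yau manifolds.

\bigskip

\noindent\emph{Convention.} Equivalences are linear over the ground field, and are regarded as dg functors by means of their kernels \cite{Or1}. Serre duality gives a canonical isomorphism
$$c:\Phi(-\otimes\omega_X)\simeq\Phi(-)\otimes\omega_Y.$$
Sections $s$ of $\omega_X^m$ and $s'$ of $\omega_Y^m$ are said to \emph{correspond} if $c^m$ carries multiplication by $s$ to multiplication by $s'$. For each $m\in\Z$ this is a bijection on global sections.

\subsection{Hodge numbers}

Our main result is the following.

\begin{theorem}\label{t1}
Let $X$ and $Y$ be smooth complex projective varieties of dimension $n$ with $D(X)\simeq D(Y)$. Then $h^{i,j}(X)=h^{i,j}(Y)$ for all $i,j$ in each of the following cases:
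\begin{enumerate}
\item[(a)] $\kappa(X,\omega_X)\geq n-2$ or $\kappa(X,\omega_X^{-1})\geq n-2$;
\item[(b)] $\kappa(X)\geq0$ and the general fibre of the Iitaka fibration of $X$ is birational to an abelian variety.
\end{enumerate}
\end{theorem}

Case (b) includes all varieties of maximal Albanese dimension.

Both cases follow from a statement about the equivalence itself. Let $Z\subset X\times Y$ be the support of the kernel of $\Phi$. Consider the equivalence relation on $X\sqcup Y$ generated by $x\sim y$ for $(x,y)\in Z$. As recalled in Section \ref{s2}, a general class meets $X$ in a smooth connected projective variety $F$, which we call the \emph{general fibre of $\Phi$}.

\begin{theorem}\label{t2}
Assume that $\omega_F$ is torsion, and that the canonical cover of $F$ is an abelian variety (possibly a point) or a K3 surface. Then (\ref{hodge}) holds.
\end{theorem}

\subsection{$p$-adic volumes}

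Let $K$ be a finite extension of $\Q_p$. For a finite extension $L/K$, let $q_L$ be the order of the residue field, and let $L_r$ be the unramified extension of degree $r$. We normalize $|\cdot|_L$ so that a uniformizer has absolute value $q_L^{-1}$. If $S$ is smooth and projective of dimension $d$ over $K$, and $\sigma$ generates $\omega_S^m$, we set
$$\vol(S,\sigma;L):=\int_{S(L)}|\sigma|_L^{1/m}.$$
Suppose $m=1$. Let $U_i$ be the components of the special fibre of a weak N\'eron model of $S_L$, and let $\nu_i$ be the order of $\sigma$ along $U_i$. Then (see \cite{LS})
\begin{equation}\label{neron}
\vol(S,\sigma;L_r)=\sum_i\#U_i(\FF_{q_L^r})\cdot q_L^{-r(d+\nu_i)}.
\end{equation}

\begin{defn}\label{tame}
We call $S$ \emph{tame} if there are a rational power $M$ of $q_K$ and a finite tamely ramified extension $K'/K$ such that
$$\limsup_{r\to\infty}\ \vol(S,\sigma;L_r)^{1/r}\leq M^{[L:K]}$$
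for every finite $L/K$, with equality when $L\supset K'$.
\end{defn}

This holds if $S$ has semistable reduction after a tame extension, by the proof of Lemma \ref{l33}.

\begin{theorem}\label{t3}
Let $D(S)\simeq D(S')$ be an equivalence over $K$, with corresponding generators $\sigma$ of $\omega_S$ and $\sigma'$ of $\omega_{S'}$. Assume that either
\begin{enumerate}
\item[(a)] $S$ is a torsor under an abelian variety, or
\item[(b)] $S$ and $S'$ are tame K3 surfaces.
\end{enumerate}
Then $\vol(S,\sigma;K)=\vol(S',\sigma';K)$.
\end{theorem}

\begin{cor}
Under these assumptions, $S(K)\neq\emptyset$ if and only if $S'(K)\neq\emptyset$.
\end{cor}

For K3 surfaces, this answers a question of Hassett--Tschinkel \cite{HT} in the tame $p$-adic case. For torsors under abelian varieties, the analogue over $\Q$ is false \cite{AAFH}.

\bigskip

We compare Hodge numbers by $p$-adic integration, following Batyrev \cite{Ba} and Ito \cite{It}. The use of Tate duality to compare integrals over dual abelian varieties is due to Groechenig--Wyss--Ziegler \cite{GWZ}. It was applied to one-dimensional sheaves on surfaces by Carocci--Orecchia--Wyss \cite{COW}. A K3 surface usually has no abelian fibration, but certain of its Hilbert schemes of points do, up to birational equivalence. We compare these first, and then invert the generating series of their volumes.

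\section{The fibration defined by an equivalence}\label{s2}

In this section we deduce Theorem \ref{t1} from Theorem \ref{t2}. Let $P$ be the kernel of $\Phi$, and let $\pi_X,\pi_Y$ be the projections of $X\times Y$.

\begin{lemma}[Relative kernel]\label{l21}
There are dense open sets $X^\circ\subset X$ and $Y^\circ\subset Y$, and smooth projective morphisms $X^\circ\to B\leftarrow Y^\circ$ with connected fibres to a smooth affine variety, with the following properties.
\begin{enumerate}
\item[(a)] Each set $X_b\sqcup Y_b$ is a class for $\sim$.
\item[(b)] Over $B$, the functor $\Phi$ is given by a kernel on $X^\circ\times_BY^\circ$. It therefore induces equivalences between the fibres over all field-valued points of $B$.
\item[(c)] The bundle $\omega_B$ has a generator $\theta$. If sections $\sigma$ of $\omega_{X^\circ/B}^m$ and $\sigma'$ of $\omega_{Y^\circ/B}^m$ correspond on each fibre, then $\sigma\theta^m$ and $\sigma'\theta^m$ correspond under $c$.
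\end{enumerate}
\end{lemma}

\begin{proof}
The fibres of $Z$ over $X$ and over $Y$ are nonempty and connected, since they are supports of indecomposable objects. By Campana's quotient theorem \cite[IV.4.16]{Ko}, a dense open subset of $X$ has a proper morphism whose fibres are the classes in $X$. The same holds for $Y$.

Since $Z$ is proper, saturated open subsets of $X$ and of $Y$ correspond bijectively. We may thus choose corresponding open sets with smooth projective quotients $X^\circ\to B$ and $Y^\circ\to B'$, where $B=\operatorname{Spec}R$ is smooth and $\omega_B$ is trivial.

The restriction $P^\circ$ of $P$ defines an equivalence between these open sets. Hence
$$R=\OO(X^\circ)=\Hom(P^\circ,P^\circ)=\OO(Y^\circ)=\OO(B').$$
The resulting morphism $B'\to B$ matches the classes. It is therefore bijective, and is an isomorphism by Zariski's main theorem. This proves (a).

An $R$-linear structure on a dg category is an $E_2$-morphism from $R$ to its Hochschild cochain complex. For $X^\circ$ and $Y^\circ$, this complex has no negative cohomology. So such a morphism is determined by its effect on $HH^0$, and our equivalence is $R$-linear. Part (b) follows from To\"en's representability theorem \cite{Toe}.

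For objects with proper support, Serre duality on $X^\circ$ is the composite of relative Serre duality over $B$ with local duality
$$\RHom_R(-,\omega_B[\dim B])\simeq\Hom_\C(-,\C)$$
for complexes with finite length cohomology. The relative isomorphism $c_{\rm rel}$ respects the first duality by definition. An $R$-linear equivalence respects the second. Thus $c=c_{\rm rel}\otimes{\rm id}_{\omega_B}$ on such objects. As isomorphisms of kernels, the two sides differ by a unit of $R$. This unit is detected on skyscraper sheaves, so it equals $1$. Since $c_{\rm rel}$ commutes with base change, (c) follows.
\end{proof}

The next lemma is Kawamata's determinant argument \cite{Ka}, keeping track of sections as in \cite{To}.

\begin{lemma}[Support property]\label{l22}
Let $\widetilde Z$ be the normalization of an irreducible component of $Z$. There are $l\geq1$ and an isomorphism $\pi_X^*\omega_X^l\simeq\pi_Y^*\omega_Y^l$ on $\widetilde Z$ whose $m$-th power sends $\pi_X^*s^l$ to $\pi_Y^*s'^l$ whenever $s$ and $s'$ are corresponding sections of $\omega^m$. The sections may be defined globally, or only on $X^\circ$ and $Y^\circ$.
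\end{lemma}

\begin{proof}
Choose a cohomology sheaf of $P$ whose support contains the component. Let $\mathcal H$ be its pullback to $\widetilde Z$ modulo torsion, and let $l>0$ be its rank. Then $c$ gives an isomorphism
$$\mathcal H\otimes\pi_X^*\omega_X\simeq\mathcal H\otimes\pi_Y^*\omega_Y,$$
and $c^m$ sends ${\rm id}\otimes s$ to ${\rm id}\otimes s'$. Take determinants on the locally free locus of $\mathcal H$. The complement has codimension at least two, so the isomorphism extends by normality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $s$ be a global section of $\omega_X^m$, with $m\neq0$. By Lemma \ref{l22}, its zero set is a union of classes. A nonzero $s$ therefore has no zeros on the general fibre $F$. Hence $\omega_F=\omega_X|_F$ is torsion, and the map defined by $|\omega_X^m|$ contracts $F$.

In case (a), this gives $\dim F\leq2$. Thus $F$ is a point, a curve of genus one, or an abelian, bielliptic, K3 or Enriques surface. Theorem \ref{t2} applies to all of these.

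In case (b), $F$ lies in a general Iitaka fibre and passes through a general point of it. So $F$ is birational to a subvariety of an abelian variety. As $\kappa(F)=0$, this subvariety is abelian by Ueno's theorem. Since $\omega_F$ is torsion, $F$ is itself abelian.
\end{proof}

\section{From volumes to Hodge numbers}\label{s3}

In this section we prove Theorem \ref{t2}, assuming Theorem \ref{t3}. Shrink $B$ so that $\omega_{X_b}$ has the same order $m$ for all $b$, and $\omega^m_{X^\circ/B}$ has a generator $\sigma$. Let $\sigma'$ be the corresponding generator on $Y^\circ$.

Choose a finitely generated ring $A\subset\C$, smooth over $\Z$, over which all the data of Section \ref{s2} are defined. In particular, we have smooth projective models $\mathcal X,\mathcal Y$, and proper models of the varieties $\widetilde Z$ carrying the isomorphisms of Lemma \ref{l22}. We enlarge $A$ as needed. Below, $K$ is a $p$-adic field with an injective homomorphism $A\to\OO_K$, and $q=q_K$.

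The theorem is a consequence of three lemmas.

\begin{lemma}[Fibre integration]\label{l31}
There is a positive function $h$ on $B(K)$ such that
\begin{align*}
q^{-n}\#\mathcal X(\FF_q)&=\int_{B(K)}h(b)\vol(X_b,\sigma_b;K)\,|\theta|,\\
q^{-n}\#\mathcal Y(\FF_q)&=\int_{B(K)}h(b)\vol(Y_b,\sigma'_b;K)\,|\theta|.
\end{align*}
\end{lemma}

\begin{proof}
Put $s=\sigma\theta^m$ and $s'=\sigma'\theta^m$. The models define norms on the pluricanonical bundles at all $\overline K$-points.

A point $(x,y)\in Z(\overline K)$ lying over $B$ lifts to an integral point of the model of some $\widetilde Z$. Hence $\|s(x)\|=\|s'(y)\|$, by Lemmas \ref{l21}(c) and \ref{l22}. Lemma \ref{l21}(a) also holds over $\overline K$, which is isomorphic to $\C$ as an $A$-algebra. It follows that $\|s\|$ and $\|s'\|$ take a single value on $X_b\sqcup Y_b$. Call this value $h(b)^{-m}$.

By Weil's formula, the measure $\|s\|^{-1/m}|s|^{1/m}$ on $X(K)$ has total mass $q^{-n}\#\mathcal X(\FF_q)$, and similarly for $Y$. Proper subvarieties have measure zero, so Fubini's theorem gives the assertion.
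\end{proof}

For $(b,\tau)\in T:=B\times\mathbb G_m$, let $X_{b,\tau}$ be the subvariety $\{\xi^m=\tau\sigma_b\}$ of the total space of $\omega_{X_b}$. This is a form of the canonical cover, and the tautological section $\xi$ generates its canonical bundle. Define $(Y_{b,\tau},\xi')$ in the same way.

\begin{lemma}[Canonical covers]\label{l32}
There are equivalences $D(X_{b,\tau})\simeq D(Y_{b,\tau})$ under which $\xi$ corresponds to $\xi'$, up to a root of unity. Moreover,
\begin{equation}\label{cover}
\vol(X_b,\sigma_b;K)=\frac1{\#\mu_m(K)}\sum_{\tau\in K^\times/K^{\times m}}|\tau|^{-1/m}\vol(X_{b,\tau},\xi;K),
\end{equation}
and similarly for $Y_b$.
\end{lemma}

\begin{proof}
The first assertion is a relative version of \cite{BM}. Let $\widetilde X$ be the complement of the zero section in $\omega_{X^\circ/B}$. A quasi-coherent complex on $\widetilde X$ is the same as a complex $G$ on $X^\circ$ with an isomorphism $G\simeq G\otimes\omega_{X^\circ/B}$. Thus $c_{\rm rel}$ lifts our equivalence to one between $\widetilde X$ and $\widetilde Y$, commuting with pushforward.

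The lift preserves the function $\tau=\xi^m/\sigma$, because $\sigma$ and $\sigma'$ correspond. As in Lemma \ref{l21}, it is linear over $T$, and so restricts to the fibres. Finite \'etale pushforward respects Serre duality. Therefore the pullbacks of $\sigma_b$ and $\sigma'_b$ correspond, and so do $\xi^m$ and $\xi'^m$.

Finally, a point of $X_b(K)$ lifts to $X_{b,\tau}(K)$ for exactly one class of $\tau$, and then in $\#\mu_m(K)$ ways. This gives (\ref{cover}).
\end{proof}

\begin{lemma}[Tameness]\label{l33}
After enlarging $A$, there is a dense open set $T^\circ\subset T$ such that $X_t$ and $Y_t$ are tame for all $t\in T^\circ(K)$.
\end{lemma}

\begin{proof}
We treat the family $X_t$. By Abramovich--Karu \cite{AK}, a compactification of $T$ has an alteration $T'$ over which the family has a proper birational model that is flat and toroidal with reduced fibres. Spread this out to a proper, flat, log smooth morphism with geometrically reduced fibres. Invert $\delta!$ in $A$, where $\delta$ is the degree of the alteration.

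A point $t$ in a suitable $T^\circ(K)$ lifts to $T'(\OO_{K'})$ for an extension $K'/K$ of degree at most $\delta$. This extension is tame. By pullback we get a normal proper log smooth scheme $W$ over $\OO_{K'}$. Its special fibre is geometrically reduced, and its generic fibre maps birationally to $S_{K'}$, where $S=X_t$.

Since the multiplicities are one, we can choose $a\in K'^\times$ so that $\xi/a$ is a regular relative logarithmic form on $W$, and is a generator along some component of the special fibre.

Let $L\supset K'$. Consider the discrete valuation ring of a component of the special fibre of a smooth $\OO_L$-model of $S_L$. Its spectrum maps to $W$ by properness. Each toroidal monomial becomes a constant times a unit, so its relative logarithmic differential is regular. Hence $\xi/a$ is regular along this component.

Smooth models stay smooth under base change. So (\ref{neron}) gives the inequality in Definition \ref{tame} for every $L/K$, with $M=|a|_K$. For $L\supset K'$, the smooth locus of the chosen component of $W$ gives equality.
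\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
A partner of a K3 surface is a K3 surface. Thus Theorem \ref{t3} applies to $X_t$ and $Y_t$ for all $t\in T^\circ(K)$. For almost every $b$, we can choose the representatives in (\ref{cover}) with $(b,\tau)\in T^\circ$. It follows that $X_b$ and $Y_b$ have equal volumes. By Lemma \ref{l31},
$$\#\mathcal X(\FF_q)=\#\mathcal Y(\FF_q).$$

Every homomorphism $A\to\FF_q$ has an injective lift to $W(\FF_q)$. Indeed, by smoothness the lifts form a ball, on which each of the countably many nonzero elements of $A$ vanishes only on a null set. So $\mathcal X$ and $\mathcal Y$ have the same point counts at all finite field valued points of $\operatorname{Spec}A$. By Katz's theorem \cite[Appendix]{HR}, $X$ and $Y$ have the same Hodge polynomial.
\end{proof}

\section{Volumes of torsors under abelian varieties}\label{s4}

In this section we prove Theorem \ref{t3}(a). Let $S$ be a torsor under an abelian variety $J$ of dimension $g$. Then $S'$ is a torsor under an abelian variety $J'$, by \cite{HN}. Conjugation by the equivalence gives Rouquier's isomorphism \cite{Ro}
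\begin{equation}\label{rou}
J\times\widehat J\simeq J'\times\widehat J',
\end{equation}
which is defined over $K$ because it is canonical.

We use Tate duality in the following form \cite[I.3]{Mi}. The pairing $H^1(K,J)\times\widehat J(K)\to\Q/\Z$ is perfect. Up to sign, its value on $([S],\ell)$ is the Brauer obstruction to representing $\ell\in\Pic^0_S(K)$ by a line bundle on $S$.

\begin{lemma}[Rational points]\label{l41}
$S(K)\neq\emptyset$ if and only if $S'(K)\neq\emptyset$.
\end{lemma}

\begin{proof}
Suppose that $S$ has a rational point. Then every $K$-point of $J\times\widehat J$ is represented by a kernel defined over $K$. By (\ref{rou}), the same holds for $S'$. In particular, every point of $\widehat J'(K)$ is represented by a line bundle on $S'$. Hence $[S']=0$. The converse is symmetric.
\end{proof}

Regard $\sigma$ as an invariant form on $J$. Define an invariant form $\widehat\sigma$ on $\widehat J$ by applying the Serre trace to $\sigma\cup\eta$, for $\eta\in\Lambda^gH^1(S,\OO_S)$. The next lemma is essentially contained in \cite{GWZ}.

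\begin{lemma}[Duality]\label{l42}
$\vol(J,\sigma;K)=\vol(\widehat J,\widehat\sigma;K)$.
\end{lemma}

\begin{proof}
Let $\phi:J\to\widehat J$ be a polarization of degree $d^2$. Its differential is contraction with the class $c_1$ of the polarization, and $c_1^g/g!=d$. Thus $\phi^*\widehat\sigma=\pm d\sigma$.

Let $k_0$ and $k_1$ be the orders of the kernel and cokernel of $\phi$ on $K$-points. Since $\phi$ is self-dual, Tate duality gives $\#H^1(K,\ker\phi)=k_1^2$ and $\#H^2(K,\ker\phi)=k_0$. The local Euler characteristic formula then yields $k_0^2/k_1^2=|d|_K^2$. The ratio of the two volumes is therefore $|d|_Kk_1/k_0=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}(a)]
By Lemma \ref{l41}, we may assume that both torsors are trivial. The Lie algebra of $J\times\widehat J$ is $\Ext^1(\OO_\Delta,\OO_\Delta)$. Up to a sign, the form $\sigma\boxtimes\widehat\sigma$ is the composite
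$$\Lambda^{2g}\Ext^1(\OO_\Delta,\OO_\Delta)\to\Ext^{2g}(\OO_\Delta,\OO_\Delta)\xrightarrow{\sigma\boxtimes\sigma}\Ext^{2g}(\OO_\Delta,\OO_\Delta\otimes\omega_{S\times S})\to K,$$
where the last map is the Serre trace.

Conjugation defines an equivalence $D(S\times S)\simeq D(S'\times S')$. It is the external product of the given equivalence with its dual. It sends $\OO_\Delta$ to $\OO_\Delta$, preserves Serre traces, and makes $\sigma\boxtimes\sigma$ correspond to $\pm\sigma'\boxtimes\sigma'$. Hence (\ref{rou}) preserves volumes. By Lemma \ref{l42},
$$\vol(J,\sigma;K)^2=\vol(J',\sigma';K)^2.\qedhere$$
\end{proof}

\section{Generating series for volumes of Hilbert schemes}\label{s5}

In this section we prove Theorem \ref{t3}(b). The form $\sigma^{\boxtimes N}$ on $S^N$ descends to a generator of the canonical bundle of the Hilbert scheme $S^{[N]}$. We use this generator for volumes, and drop the forms from the notation.

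By an \emph{exponential sum} we mean a function $r\mapsto\sum n_\alpha\alpha^r$ on the positive integers, where the sum is finite, $n_\alpha\in\Z\setminus\{0\}$, and the $\alpha\in\C^\times$ are distinct. Its \emph{length} is $\sum|n_\alpha|$. Its \emph{radius} is $\max|\alpha|$, which is also the upper limit of the $r$-th root of its absolute value. The volumes in (\ref{neron}) are exponential sums.

We again need three lemmas. Sums over field extensions are taken inside a fixed algebraic closure.

\begin{lemma}[Exponential formula]\label{l51}
For every finite extension $L/K$,
$$\sum_{N\geq0}\vol(S^{[N]};L)\,t^N=\exp\Big(\sum_{E/L}|\disc(E/L)|_L\,\vol(S;E)\,\frac{t^{[E:L]}}{[E:L]}\Big).$$
\end{lemma}

\begin{proof}
Outside a null set, a point of $S^{[N]}(L)$ is a subscheme isomorphic to the spectrum of an \'etale algebra $\mathbb E=\prod E_i$. The $L$-points of the Weil restriction $\operatorname{Res}_{\mathbb E/L}S$ cover the locus of such subschemes $\#\operatorname{Aut}(\mathbb E)$ times.

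Each of the two local coordinates on $S$ contributes a Jacobian factor $|\disc\mathbb E|_L^{1/2}$. So this locus has volume
$$\frac{|\disc\mathbb E|_L}{\#\operatorname{Aut}(\mathbb E)}\prod_i\vol(S;E_i).$$
Summing over $\mathbb E$ gives the formula.
\end{proof}

For the affine plane, this is the relation between Hilbert schemes and Bhargava's mass formula; see \cite{WY}.

\begin{lemma}[Uniformity]\label{l52}
The radius of $r\mapsto\vol(S;L_r)$, and indeed the absolute value of each of its $\alpha$, lies in $q_L^{\Z/2}$. Its length is bounded in terms of $(S,\sigma)$ and the ramification index $e(L/K)$.
\end{lemma}

\begin{proof}
The first assertion follows from (\ref{neron}) and Deligne's theorem on weights.

For the second, embed $S$ in $\mathbb P^a$. Partition its points according to the first coordinate of maximal absolute value. This reduces us to integral points of affine charts, subject to congruence conditions. Each chart is covered by finitely many open sets $\{uv\Delta\neq0\}$ on which $S$ is defined by $a-2$ equations with Jacobian minor $\Delta$, and on which
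$$\sigma=v(u\Delta)^{-l}\,dx_i\wedge dx_j.$$
Here $u,v$ are polynomials, and $x_i,x_j$ are the coordinates complementary to the minor.

By the Nullstellensatz, there is $\epsilon>0$, independent of $L$, such that every integral point satisfies $|uv\Delta|_K\geq\epsilon$ for one of these open sets. Subdivide by the first such open set, and by the valuations of $u,v,\Delta$. The number of pieces is bounded in terms of $e(L/K)$.

By Hensel's lemma, the volume of a piece over $L_r$ is a power of $q_L^r$ times the number of solutions of its defining conditions modulo $p^k$, with $k$ independent of $L$. In Witt coordinates, these solutions are the $\FF_{q_L^r}$-points of a constructible set. The number of variables, and the number and degrees of the equations, are bounded in terms of $e(L/K)$. Bombieri's bound on the total degree of the zeta function \cite{Bo} now bounds the length.
\end{proof}

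\begin{lemma}[Comparison]\label{l53}
Let $S,S'$ be derived equivalent K3 surfaces over $K$, with corresponding forms. There is an integer $\gamma\geq1$ such that
$$\vol(S^{[N]};L)=\vol(S'^{[N]};L)$$
for every finite extension $L/K$ and every $N=\gamma k^2+1$ with $k\geq1$.
\end{lemma}

We postpone the proof of Lemma \ref{l53} to Section \ref{s6}. Here we show how its identities force equality for $N=1$.

\begin{proof}[Proof of Theorem \ref{t3}(b)]
Let $M$ be the larger of the two constants in Definition \ref{tame}. By symmetry, we may assume that it belongs to $S$; let $K'$ be the associated tame extension. Put
$$V(E)=M^{-[E:K]}\vol(S;E),\qquad V'(E)=M^{-[E:K]}\vol(S';E).$$
Suppose that $V\neq V'$.

Write the radius of $r\mapsto V(E_r)-V'(E_r)$ as $q_E^{d(E)}$, allowing $d(E)=-\infty$. By tameness and Lemma \ref{l52}, the finite values $d(E)$ are nonpositive rational numbers with bounded denominators. Choose $L$ for which $d:=d(L)$ is maximal, and set $q=q_L$. Lemma \ref{l52} gives
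\begin{equation}\label{unif}
V(E),\,V'(E)\leq C,\qquad |V(E)-V'(E)|\leq Cq_E^d,
\end{equation}
with $C$ depending only on $e(E/K)$.

Define
$$c_N(r)=M^{-N[L_r:K]}\vol(S^{[N]};L_r),\qquad b_e(r)=\frac1e\sum_E|\disc(E/L_r)|_{L_r}V(E),$$
where $E$ runs over the totally ramified extensions of $L_r$ of degree $e$. Define $c'_N$ and $b'_e$ similarly. Then $b_1(r)=c_1(r)=V(L_r)$, and Lemma \ref{l51} becomes
\begin{equation}\label{gen}
\sum_{N\geq0}c_N(r)t^N=\exp G,\qquad G=\sum_{e,f\geq1}b_e(fr)\frac{t^{ef}}f.
\end{equation}
The $c_N$ are exponential sums. By induction on $e$, so are the $b_e$. Indeed, a term $n_\alpha\alpha^r$ of $b_e$ contributes the factor $(1-\alpha^rt^e)^{-n_\alpha}$ to (\ref{gen}).

Serre's mass formula \cite{Se} states that $\frac1e\sum_E|\disc(E/L_r)|_{L_r}=q^{r(1-e)}$. Together with (\ref{unif}), it gives, for fixed $e$,
\begin{equation}\label{mass}
b_e(r),\,b'_e(r)=O\big(q^{r(1-e)}\big),\qquad b_e(r)-b'_e(r)=O\big(q^{r(d+1-e)}\big).
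\end{equation}

Let $\rho_e$ be the larger of the radii of $b_e$ and $b'_e$. Thus $\rho_e\leq q^{1-e}$. Equality holds for $e=e(LK'/L)$. To see this, take $r$ divisible by the residue degree of $LK'/L$. The extension $L_rK'/L_r$ is then totally and tamely ramified, so it contributes $q^{r(1-e)}V(L_rK')/e$ to $b_e(r)$. Now use the equality in Definition \ref{tame}. It follows that
$$\lambda:=\sup_e\rho_e^{1/e}>q^{-1},$$
and that the supremum is attained, for only finitely many $e$. Also $q^d\leq\rho_1\leq\lambda$. We distinguish two cases.

\medskip

\noindent\emph{Case 1: $q^d<\lambda$.} Put $\vartheta=q^d/\lambda<1$. Define $a_j(r)\geq0$ by
$$\sum_{j\geq0}a_j(r)t^j=\int_0^1\exp\big(uG+(1-u)G'\big)\,du.$$
Then $a_j(r)=O(\lambda^{jr})$, and
\begin{equation}\label{diff}
c_N(r)-c'_N(r)=\sum_{ef\leq N}\frac{b_e(fr)-b'_e(fr)}f\,a_{N-ef}(r).
\end{equation}

We claim that, if $j$ is sufficiently divisible, $a_j(r)\lambda^{-jr}$ is bounded below by a positive constant for all large $r$.

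Choose $e_0$ with $\rho_{e_0}=\lambda^{e_0}$. Suppose this radius is that of $b_{e_0}$; the other case is the same. Since $c_{e_0}\geq b_{e_0}\geq0$, the radius of $c_{e_0}$ is also $\lambda^{e_0}$. Choose $f_0$ so that all geometric components of the special fibre of a weak N\'eron model of $S_L^{[e_0]}$ are defined over $\FF_{q^{f_0}}$. By (\ref{neron}) and the Lang--Weil estimate, $c_{e_0}(f_0r)\lambda^{-e_0f_0r}$ is bounded below for large $r$.

Now expand $c_{e_0}(f_0r)$ by (\ref{gen}). There is $\epsilon>0$ such that, for each large $r$, some pair $(e,f)$ with $ef\leq e_0$ satisfies
$$b_e(ff_0r)\geq\epsilon\lambda^{eff_0r}.$$
All terms in the expansion of $a_j(r)$ are nonnegative. So the claim holds whenever $e_0!f_0$ divides $j$.

Fix $N=\gamma k^2+1$ with $k$ divisible by $e_0!f_0$. The left side of (\ref{diff}) vanishes by Lemma \ref{l53}. By (\ref{mass}), the term indexed by $(e,f)$ is
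$$O\Big(\lambda^{Nr}\big(\vartheta(q\lambda)^{1-e}\big)^{fr}\Big).$$
For $(e,f)\neq(1,1)$ this is $O(\lambda^{Nr}\vartheta_1^r)$, where
$$\vartheta_1=\vartheta\max\{\vartheta,(q\lambda)^{-1}\}<\vartheta.$$
Dividing by $a_{N-1}(r)$, we obtain $b_1(r)-b'_1(r)=O((\vartheta_1\lambda)^r)$. This is impossible, because $b_1-b'_1$ has radius $q^d=\vartheta\lambda$.

\medskip

\noindent\emph{Case 2: $q^d=\lambda$.} Let $\bar b_e(r)$ be the sum of the terms of $b_e(r)$ with $|\alpha|=\lambda^e$, divided by $\lambda^{er}$. Define $\bar c_N(r)$ in the same way. Formula (\ref{gen}) holds for these leading parts, and only finitely many $\bar b_e$ are nonzero.

By (\ref{neron}), the $\alpha$ occurring in $\bar c_N$ are roots of unity, since they come from the Frobenius permutation of a set of components. By induction, the same is true for $\bar b_e$. So $\bar b_e$ is periodic. It is nonnegative, because $b_e\geq0$ and $b_e(r)\lambda^{-er}-\bar b_e(r)\to0$.

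Write $\bar b_e(r)=\sum_\alpha n_{e,\alpha}\alpha^r$. Evaluation at a period gives $\sum_\alpha n_{e,\alpha}\geq0$. Consequently
$$\sum_{N\geq0}\bar c_N(r)t^N=\prod_{e,\alpha}(1-\alpha^rt^e)^{-n_{e,\alpha}}$$
is a rational function of degree at most zero, with poles at roots of unity.

For fixed $r$, the coefficient $\bar c_N(r)$ is therefore a quasi-polynomial in $N\geq1$. The same holds for $\bar c'_N(r)$. Let $\varpi$ be a common period. On the progression $N\equiv1\pmod\varpi$, both are polynomials. They agree at infinitely many points by Lemma \ref{l53}, and hence at $N=1$. Thus $b_1-b'_1$ has radius less than $\lambda=q^d$, which is again a contradiction.
\end{proof}

\section{Comparison of Hilbert schemes}\label{s6}

This section contains the proof of Lemma \ref{l53}. We first replace the Hilbert schemes by relative Picard varieties, and then compare these by a Fourier--Mukai transform.

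We use the following facts, due to Mukai \cite{Mu}; see also \cite[Ch.~10]{HL}. The space of simple sheaves with Mukai vector $w$ on a K3 surface is smooth of dimension $w^2+2$. It has a symplectic form, given on $\Ext^1(G,G)$ by the Yoneda product, multiplication by $\sigma$, and the Serre trace. Equivalences preserve this form when the forms on the surfaces correspond. For a family $\mathcal G$ over a smooth base, the pulled back form is, up to sign, the image of $\sigma$ under the correspondence ${\rm ch}_2(\mathcal G)$. In dimension $2g$, we use the measure defined by the $g$-th power of the form divided by $g!$.

\subsection{Relative Picard varieties}

Let $h$ be a base point free line bundle on $S$ with $h^2=2g-2>0$. Then $|h|=\mathbb P^g$, and the general member is a smooth connected curve of genus $g$. Let $\mathcal P^e_h$ be the relative Picard variety of degree $e$ over the locus of smooth members. It is geometrically irreducible.

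For $x\in\mathcal P^e_h(L)$, let $\ob(x)\in\operatorname{Br}(L)=\Q/\Z$ be the obstruction to representing $x$ by a sheaf over $L$. The next lemma follows the method of \cite{GWZ,COW}.

\begin{lemma}[Independence of the degree]\label{l61}
If $g$ is odd, then for every $e$,
$$\int_{\mathcal P^e_h(L)}\exp(2\pi i\ob)=\vol(S^{[g]};L).$$
\end{lemma}

\begin{proof}
Let $C\in|h|(L)$ be smooth, with Jacobian $J$. We use two results of Lichtenbaum \cite{Li}:
\begin{enumerate}
\item[(i)] the homomorphism $\ob$ vanishes on $J(L)$ if and only if $\Pic^1_C(L)\neq\emptyset$, that is, $C$ has period one;
\item[(ii)] the index $I$ of $C$ divides twice the period, and equals the period if $(2g-2)/I$ is even.
\end{enumerate}
Since $g$ is odd, (ii) shows that period one implies index one. In that case, $\ob$ vanishes identically and every $\Pic^e_C$ is a trivial torsor. Otherwise, $\Pic^e_C(L)$ is either empty or a coset of $J(L)$, and $\ob$ is a nontrivial character of $J(L)$.

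So the integral over $\Pic^e_C(L)$ is the volume of $J(L)$ if $I=1$, and is zero otherwise. In both cases it is independent of $e$.

The fibration $\mathcal P^e_h\to|h|$ is Lagrangian. The symplectic form pairs the vertical space $H^1(\OO_C)$ with $T_C|h|=H^0(\OO_C(C))$, through $\sigma$ and Serre duality on $C$. Thus a volume form on the base induces the same invariant fibre measure for every $e$. By Fubini's theorem, we may take $e=g$.

A general line bundle of degree $g$ has a unique effective divisor, and $g$ general points of $S$ lie on a unique member of $|h|$. This identifies $\mathcal P^g_h$ birationally with $S^{[g]}$, and $\ob$ vanishes on the common open set. The description by ${\rm ch}_2$ identifies the symplectic form with the form induced by $\pm\sum_i{\rm pr}_i^*\sigma$. So the measures agree.
\end{proof}

\begin{lemma}[Deformation]\label{l62}
Over $\overline K$, every simple pure one-dimensional sheaf with determinant $h$ deforms to a line bundle on a smooth member of $|h|$.
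\end{lemma}

\begin{proof}
The component of the space of simple sheaves containing it is symplectic of dimension $2g$. It maps to $|h|$ by the Fitting support.

For a family supported on a fixed curve, ${\rm ch}_2$ is represented by cycles supported over that curve. Such cycles act trivially on $\sigma$. Hence the fibres of the support map are isotropic, and have dimension at most $g$. The support map is therefore dominant. Finally, a pure sheaf with smooth Fitting support is a line bundle on it.
\end{proof}

\subsection{The Fourier--Mukai transform}

We need the standard description of partners as moduli spaces, over the field $K$. For the results on moduli and on the Torelli theorem used here, see \cite{Hu}; compare also \cite{HT}.

\begin{lemma}\label{l63}
There is an ample line bundle $H$ on $S$ such that $S'$ is a fine moduli space of $H$-stable torsion-free sheaves, with a universal sheaf $\mathcal E$ defined over $K$. Under the equivalence with kernel $\mathcal E$, the form $\sigma$ corresponds to $\pm\sigma'$.
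\end{lemma}

\begin{proof}
Let $v=(r,\ell,s)$ be the Mukai vector on $S$ corresponding to a point of $S'$. We can arrange $r>0$ by line bundle twists, the spherical twist in $\OO_S$, and a shift. These operations are defined over $K$ and preserve $\sigma$.

The object $G$ corresponding to $\OO_{S'}$ satisfies $\chi(v,G)=\pm1$. For an ample $H_0$ and large $j$, the ample bundle $H=\det G\otimes H_0^{jr}$ therefore satisfies $\gcd(r,\ell\cdot H,s)=1$. So the moduli space $S''$ of $H$-stable sheaves with vector $v$ is a K3 surface. It has a universal sheaf over $K$, which defines an equivalence.

The composite $D(S'')\simeq D(S')$ preserves the class of a point. It induces a Hodge isometry on $H^2$, which is Galois equivariant in \'etale cohomology. After a change of sign, a unique element of the Weyl group makes this isometry preserve the ample cones. By uniqueness, the result is still Galois equivariant. The isomorphism given by the Torelli theorem thus descends to $K$.

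Finally, the correspondence of two-forms defined by $c$ is the action on Hochschild homology. Up to sign, it agrees with the cohomological transform \cite{MS}. Reflections fix two-forms, which proves the last assertion.
\end{proof}

We can now finish the proof of Lemma \ref{l53}.

\begin{proof}
Let $\Psi:D(S)\to D(S')$ be the inverse of the equivalence with kernel $\mathcal E$. The derived fibre of $\Psi(G)$ at $y$ is $\RHom(\mathcal E_y,G)$. Since $\mathcal E_y$ has positive rank, there is a unique rational Mukai vector $w=(0,H,s_0)$ with $\chi(\mathcal E_y,w)=0$. For $a$ sufficiently divisible, the line bundles on smooth members of $|aH|$ with vector $aw$ form one of the varieties $\mathcal P^e_{aH}$.

We claim that, for $a$ sufficiently divisible and every geometric point $y$, a general $G\in\mathcal P^e_{aH}$ satisfies
\begin{equation}\label{orth}
\RHom(\mathcal E_y,G)=0.
\end{equation}

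By the Mehta--Ramanathan theorem \cite[Ch.~7]{HL}, $\mathcal E_y$ restricts to a semistable bundle on some smooth curve $C\in|a_0H|$. By Faltings's criterion \cite{Fa}, there is a nonzero bundle $G_0$ on $C$ satisfying (\ref{orth}). This condition is open in both $y$ and $G_0$. Direct sums of copies of $G_0$ deform to stable bundles on $C$, which are simple sheaves on $S$. Their Mukai vectors are multiples of $w$. By Lemma \ref{l62}, the claim holds near $y$ for all sufficiently divisible $a$. Finitely many of these neighbourhoods cover $S'$, which proves the claim.

For any pure one-dimensional $G$, we have $\Ext^2(\mathcal E_y,G)=\Hom(G,\mathcal E_y)^*=0$. Thus $\Psi(G)$ is locally a two-term complex of vector bundles. For general $G\in\mathcal P^e_{aH}$, its differential is generically invertible by (\ref{orth}). Hence $\Psi(G)[1]$ is a simple pure one-dimensional sheaf.

Let $h'$ be its determinant. By (\ref{orth}), the support can be made to avoid any given point. So $h'$ is base point free. The Mukai pairing gives $h'^2=a^2H^2$. The class $h'$ is Galois invariant and linear in $a$. After replacing $a$ by a multiple, it is therefore represented by a line bundle over $K$.

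An equivalence identifies deformation spaces. So Lemma \ref{l62}, applied on $S'$, shows that $\Psi[1]$ induces a birational map over $K$,
$$\mathcal P^e_{aH}\dashrightarrow\mathcal P^{e'}_{h'}.$$
This map preserves the symplectic forms up to sign. It also preserves $\ob$, since it comes from an isomorphism of the $\mathbb G_m$-gerbes of simple sheaves.

For even $a$, the genus $g=a^2H^2/2+1$ is odd. Lemma \ref{l61} then gives
$$\vol(S^{[g]};L)=\vol(S'^{[g]};L)$$
for every finite $L/K$. Fix one even $a$ satisfying all the divisibility conditions above. The argument applies to each of its positive multiples, so we may take $\gamma=a^2H^2/2$.
\end{proof}

\end{document}
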